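# Boundary values of $\bar\partial$-cohomology and the Plancherel decomposition of semisimple symmetric spaces

Claude

*Autonomous unpublished manuscript*

### Abstract

Let $Y=G/H$ be a symmetric space of a connected linear semisimple group, and let $L^2(Y)_k$ be the part of its Plancherel decomposition with $k$ continuous parameters. To each $k$ we attach finitely many $G$-invariant cones in the tangent bundle of $Y$, disjoint for different $k$. We prove that every function in $L^2(Y)_k$ is a boundary value of $\bar\partial$-cohomology on tuboids having these cones as profiles. We determine the space of all such boundary values and the analytic wave front set of $L^2(Y)_k$, and find that both are described by the same closed cone. This carries out the Gelfand–Gindikin program at the level of germs of tubes, for the whole spectrum and with all multiplicities.

## Introduction

Gelfand and Gindikin proposed in [GG77] to explain the series of representations in $L^2(G/H)$ by complex geometry. Each series should consist of boundary values from its own tubes with edge $Y=G/H$. Where the tubes are not convex, $\bar\partial$-cohomology should replace holomorphic functions.

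The convex cases are well understood. The holomorphic discrete series was treated in [O82], [S86] and [HÓØ91]. For non-compactly causal spaces, Gindikin, Krötz and Ólafsson [GKÓ03, GKÓ04] realized one multiplicity-free subspace of the most continuous spectrum. The problem of reaching the other multiplicities, and of separating them geometrically, was posed in [GKÓ03]. Non-convex tubes were studied for hyperboloids [G93] and for a class of cones in $\mathbb R^n$ [GI18]. In general $Y$ carries no invariant convex cone, and we know of no earlier realization of its entire spectrum by boundary values.

Write $\mathfrak q$ for the tangent space at the base point. Let $\mathfrak q_k$ be the set of regular semisimple elements whose Cartan subspace has a $k$-dimensional split part. In Section 1 we divide a dense part of $\mathfrak q_k$ into finitely many $H$-invariant open cones $V$. Each carries a compact cycle of some dimension $d(V)$ and an orientation line bundle $\mathcal L$. Let $\mathbf H_k$ be the sum of the spaces of germs of classes in $H^{d(V)}(U,\mathcal O\otimes\mathcal L)$, where $U$ is a tuboid with edge $Y$ and profile $G\times_HV$. Evaluation on the cycles gives a $G$-equivariant boundary value mapping $b$ from $\mathbf H_k$ to the hyperfunctions on $Y$. Our main result (Theorems 2.3.2 and 3.4.1) is
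$$L^2(Y)_k\ \subseteq\ b(\mathbf H_k)=\{u\in\mathcal B(Y): \mathrm{WF}_A(u)\subseteq G\times_H\overline{\mathfrak q_k}\}.$$
No smaller closed cone contains the wave front sets of all functions in $L^2(Y)_k$. The case $k=0$ is the full discrete spectrum, and the largest $k$ gives the full most continuous spectrum. We also show that the summands indexed by cuspidal parabolic subgroups and their open orbits are separated by disjoint open cones in $T^*Y$ (Theorem 3.4.2).

The statement concerns germs. The profiles are $G$-invariant, but the tuboid may depend on the function. We do not obtain Hardy norms on a fixed invariant domain, as [GKÓ04] does for its subspace.

Section 2 rests on Sato's theory of microfunctions [SKK73]. Boundary values of cohomology classes along cycles were introduced by Cordaro, Gindikin and Trèves [CGT95], and their treatment by the Fourier–Sato transform is due to Schapira [Sch98]. Section 3 uses the Plancherel theorem of Delorme and of van den Ban and Schlichtkrull. The study of representations through their singular spectrum goes back to Kashiwara and Vergne [KV79]; see [HHÓ16] and [HW17] for later work. Those papers use cones in $\mathfrak g^*$, which cannot distinguish equivalent subrepresentations. We work in $T^*Y$.

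## 1. Invariant cones and their cycles

The singular spectrum of a boundary value from a convex cone lies in the dual cone. For a non-convex cone the appropriate dual depends on a cycle. In this section we construct the cones and cycles and compute their duals.

### 1.1. Cartan subspaces

Let $G$ be a connected real form of a connected complex semisimple group $G_{\mathbb C}$. Let $\tau$ be an involution of $G_{\mathbb C}$ preserving $G$, let $H$ be an open subgroup of $G^\tau$, and put $H_{\mathbb C}=(G_{\mathbb C}^\tau)_0$. Choose a Cartan involution $\theta$ commuting with $\tau$, with fixed group $K$, and write $\mathfrak g=\mathfrak h+\mathfrak q=\mathfrak k+\mathfrak p$.

We abbreviate $\mathrm{Ad}(g)X$ to $gX$. The Killing form $B$ identifies $\mathfrak q$ with $\mathfrak q^*$, and both $TY$ and $T^*Y$ with $G\times_H\mathfrak q$. Norms refer to the inner product $(X,X')=-B(X,\theta X')$.

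Each $X\in\mathfrak q$ is the sum of commuting elliptic, hyperbolic and nilpotent elements $X_e,X_h,X_n\in\mathfrak q$. Put $X_s=X_e+X_h$. A *Cartan subspace* is a maximal abelian subspace $\mathfrak c\subseteq\mathfrak q$ consisting of semisimple elements. It splits as $\mathfrak c_e\oplus\mathfrak c_h$, and $\dim\mathfrak c_h$ is its *split dimension*. The roots of $\mathfrak c$ in $\mathfrak g_{\mathbb C}$ form a root system spanning the dual of $\mathfrak c_{\mathbb R}=i\mathfrak c_e+\mathfrak c_h$. Its Weyl group $\mathcal W$ is realized in $H_{\mathbb C}$.

We use the following standard facts (cf. [KR71], [OM80], [Se87]).

**(C1)** There are finitely many $H$-classes of Cartan subspaces, and each has a $\theta$-stable member. All complexified Cartan subspaces are $H_{\mathbb C}$-conjugate. The regular semisimple elements, i.e. those whose centralizer in $\mathfrak q$ is a Cartan subspace, form an open dense set.

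**(C2)** Semisimple $H$-orbits in $\mathfrak q$ are closed. Let $\xi\in\mathfrak q$ be semisimple and let $E\in\mathfrak q$ be a non-zero nilpotent element commuting with $\xi$. Then there is an $\mathfrak{sl}_2$-triple $(A,E,F)$ centralizing $\xi$, with $A\in\mathfrak h$ and $F\in\mathfrak q$. In particular $X_s\in\overline{H_0X}$ for all $X\in\mathfrak q$.

**(C3)** In the centralizer in $\mathfrak q$ of a semisimple element of $\mathfrak q$, all maximal abelian subspaces of hyperbolic elements are conjugate. The same holds for elliptic elements.

**(C4)** All fibres of the quotient map $\mathfrak q_{\mathbb C}\to\mathfrak c_{\mathbb C}/\mathcal W$ have the same dimension.

**(C5)** Two elements of $\mathfrak c_{\mathbb R}$ which are $G_{\mathbb C}$-conjugate are $\mathcal W$-conjugate.

For (C5), note that dominant elements of $\mathfrak c_{\mathbb R}$ remain dominant in a Cartan subalgebra containing $\mathfrak c$, if the orderings are compatible.

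### 1.2. The cones $\mathfrak q_k$

The sets $\mathfrak q_k$ of the introduction are disjoint $H$-invariant open cones with dense union. We consider only those $k$ for which $\mathfrak q_k\neq\emptyset$.

For semisimple $\xi\in\mathfrak q$, let $r_+(\xi)$ and $r_-(\xi)$ be the largest and smallest split dimension of a Cartan subspace containing $\xi$. By (C3), a hyperbolic element of $\mathfrak q$ commuting with $\xi$ lies together with $\xi$ in a Cartan subspace of split dimension $r_+(\xi)$. The same holds for elliptic elements and $r_-(\xi)$. Consequently
$$r_+(\xi)=r_+(\xi_e),\qquad r_-(\xi)=r_-(\xi_h).\tag{1.2.1}$$

**Proposition 1.2.1.** *We have $\overline{\mathfrak q_k}=\{\xi\in\mathfrak q: r_-(\xi_s)\le k\le r_+(\xi_s)\}$.*

**Proof.** Let $\xi\in\overline{\mathfrak q_k}$. Then $\xi_s\in\overline{\mathfrak q_k}$ by (C2). The action map $H\times\mathfrak z_{\mathfrak q}(\xi_s)\to\mathfrak q$ is submersive at $(\mathbf 1,\xi_s)$. Hence $\xi_s$ commutes with an element of $\mathfrak q_k$, and so lies in a Cartan subspace of split dimension $k$.

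Conversely, suppose $r_-\le k\le r_+$, where $r_\pm=r_\pm(\xi_s)$. We claim that $\xi\in\overline{\mathfrak q_{r_+}}\cap\overline{\mathfrak q_{r_-}}$. This is clear if $\xi_n=0$. Otherwise apply (C2) to $E=\xi_n$. The element $E+\varepsilon F$ commutes with $\xi_s$. It is hyperbolic for $\varepsilon>0$ and elliptic for $\varepsilon<0$. Thus $\xi+\varepsilon F$ lies in $\overline{\mathfrak q_{r_+}}$, respectively $\overline{\mathfrak q_{r_-}}$, which proves the claim.

It remains to treat $r_-<k<r_+$. Let $S$ be the set of $X\in\mathfrak q$ such that two linearly independent roots vanish on $X_s$. By (C4) it is a real algebraic set of codimension at least two. If $X\notin S$, then the intersection of $\mathfrak q$ with the centre of $\mathfrak z_{\mathfrak g}(X_s)$ has codimension at most one in every Cartan subspace containing $X_s$. Hence $r_+(X_s)-r_-(X_s)\le1$. By the first paragraph, the closed sets
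$$\bigcup_{j<k}\overline{\mathfrak q_j}\qquad\text{and}\qquad\bigcup_{j>k}\overline{\mathfrak q_j}$$
are therefore disjoint outside $S$.

Let $D$ be an open ball around $\xi$. Then $D\setminus S$ is connected, and by the claim it meets both sets. So they do not cover it, and $D$ meets $\overline{\mathfrak q_k}$. ∎

### 1.3. Chamber cones

Let $\mathfrak c$ be a $\theta$-stable Cartan subspace. We identify it with $\mathfrak c_{\mathbb R}$ by the isometry $X\mapsto iX_e+X_h$, which commutes with $N_H(\mathfrak c)$. In this way $\mathfrak c$ acquires an action of $\mathcal W$ and open Weyl chambers. The chambers consist of regular elements.

By (C5), an element of $G_{\mathbb C}$ which preserves a chamber of $\mathfrak c_{\mathbb R}$ fixes it pointwise. Hence $N_H(\mathfrak c)$ acts through $\mathcal W$.

**Definition 1.3.1. (Chamber cones)** A *chamber cone* is a set $V=H\omega$, where $\omega$ is an open chamber of a $\theta$-stable Cartan subspace. We write $\mathcal V_k$ for the set of chamber cones contained in $\mathfrak q_k$. ∎

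Put $Z=Z_H(\mathfrak c)$. The map $H/Z\times\omega\to V$ is submersive. It is also injective, since an element of $H$ which moves one point of $\omega$ to another normalizes $\mathfrak c$ and preserves $\omega$. Thus $V$ is open and diffeomorphic to $H/Z\times\omega$. In the same way, two chamber cones are equal or disjoint. By (C1), the set $\mathcal V_k$ is finite and its union is dense in $\mathfrak q_k$.

Set
$$Z_K=Z\cap K,\qquad \Gamma=(H\cap K)/Z_K,\qquad d(V)=\dim\Gamma.$$
The polar decompositions of $Z$ and $H$ show that the two maps
$$V\longleftarrow H/Z_K\times\omega\longrightarrow\Gamma\tag{1.3.1}$$
are fibrations with contractible fibres. The second sends $(\exp(A)xZ_K,X)$ to $xZ_K$, for $A\in\mathfrak h\cap\mathfrak p$ and $x\in H\cap K$.

The orientation sheaf of $\Gamma$ is given by a character $Z_K\to\{\pm1\}$, which extends uniquely to $Z$. We obtain a $G$-equivariant local system $\mathcal L\simeq\mathcal L^*$ of complex lines on $G\times_HV=G/Z\times\omega$. The fundamental class of $\Gamma$ defines a non-zero class
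$$\gamma_V\in H_{d(V)}(V;\mathcal L).$$
It is fixed by $H\cap K$ and by $H_0$, hence by $H$.

### 1.4. The dual cone of a cycle

For $\xi\in\mathfrak q$ put $V_\xi^-=\{X\in V:B(\xi,X)<0\}$.

**Definition 1.4.1.** The *dual cone* $\gamma^*$ of a class $\gamma\in H_d(V;\mathcal L)$ is the set of $\xi\in\mathfrak q$ such that $\gamma$ has no representative supported in $V_\xi^-$. ∎

For a point in a convex cone this is the usual dual cone. Since cycles are compact, $\gamma^*$ is closed. It is $H_0$-invariant, and $\gamma_V^*$ is $H$-invariant.

**Lemma 1.4.2.** *For every chamber cone $V$ we have $-\theta V\subseteq\gamma_V^*$.*

**Proof.** By invariance it suffices to treat $\xi=-\theta\lambda$ with $\lambda\in\omega$. For $h\in H$ write $\zeta=h^{-1}\xi$, and define a function on $H/Z_K\times\omega$ by
$$\varphi(h,X)=(\lambda,hX)-(\lambda,X)=B(\zeta-\xi,X).$$
Suppose that $\xi\notin\gamma_V^*$. Two elements of a chamber have non-negative inner product. So by (1.3.1), $\gamma_V$ lifts to a cycle $c$ supported in $\{\varphi<0\}$. Choose a compact convex set $\omega_0\subseteq\omega$ containing $\lambda$ and the projection of the support of $c$. We shall deform $c$ inside $\{\varphi<0\}$ until $X=\lambda$.

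For $A\in\mathfrak h$, the derivative of $\varphi(h\exp(sA),X)$ at $s=0$ is $(A,a)$, where $a=-\theta[X,\zeta]\in\mathfrak h$. If $a=0$, then $\zeta\in\mathfrak c$. In that case $h$ normalizes $\mathfrak c$, and $\varphi=(\lambda,wX-X)$ for some $w\in\mathcal W$. For $X\in\omega_0$ this number is either $0$ or at most $-\delta$, with a fixed $\delta>0$. Choose $0<\varepsilon<\delta$ such that $\varphi<-\varepsilon$ on $c$.

We claim that there is $C>0$ with
$$|a|\ge C(1+|\zeta|)\qquad\text{whenever }\varphi(h,X)=-\varepsilon,\ X\in\omega_0.\tag{1.4.1}$$
Otherwise there is a sequence on this level set with $|a_j|/(1+|\zeta_j|)\to0$ and $X_j\to X\in\omega_0$. If $(\zeta_j)$ has a bounded subsequence, then, as $H\xi$ is closed, we obtain a point with $a=0$ and $\varphi=-\varepsilon$. This was excluded. If $|\zeta_j|\to\infty$, then a limit point of $\zeta_j/|\zeta_j|$ is a non-zero nilpotent element commuting with $X$. This is impossible since $X$ is regular semisimple, and (1.4.1) follows.

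For an initial point $(h_0,X_0)$ with $X_0\in\omega_0$, solve
$$\dot X=\lambda-X_0,\qquad h^{-1}\dot h=-R\,(1+|\zeta|^2)^{-1/2}\,a\qquad(0\le s\le1).$$
The right hand sides are bounded and $Z_K$-equivariant, so this defines a homotopy on $H/Z_K\times\omega_0$. Along it,
$$\dot\varphi=B(\zeta-\xi,\lambda-X_0)-R\,(1+|\zeta|^2)^{-1/2}|a|^2.$$
For large $R$, (1.4.1) makes this negative wherever $\varphi=-\varepsilon$. Hence $c$ is deformed into a cycle $c'$ in $H/Z_K\times\{\lambda\}$ on which $\varphi<0$.

Now let $A\in\mathfrak h\cap\mathfrak p$. The operator $\mathrm{ad}\,A$ is symmetric, and $e^x\ge1+x$ gives
$$\varphi(\exp A,\lambda)\ge(\lambda,[A,\lambda])=B(A,[\theta\lambda,\lambda])=0.$$
Therefore the image of $c'$ in $\Gamma$ misses the base point. Such a cycle cannot represent the fundamental class, a contradiction. ∎

**Lemma 1.4.3.** *Let $V\in\mathcal V_k$ and let $\gamma\in H_d(V;\mathcal L)$ be any class, of any degree. Then $\gamma^*\subseteq\overline{\mathfrak q_k}$.*

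**Proof.** Let $\xi\notin\overline{\mathfrak q_k}$. By Proposition 1.2.1 also $\xi_s\notin\overline{\mathfrak q_k}$. By (C2), $\xi\in\gamma^*$ would imply $\xi_s\in\gamma^*$. So we may assume that $\xi$ is semisimple. It then commutes with no element of $V$.

The cone $V$ deformation retracts onto an $H$-orbit $O$, which is closed in $\mathfrak q$ and does not contain $0$. For $\kappa>0$ consider the function
$$\psi(X)=B(\xi,X)+\kappa\log|X|\qquad(X\in O).$$
Its derivative at $X$ along $A\in\mathfrak h$ is
$$D_X(A)=B([X,\xi],A)+\kappa\,\frac{([A,X],X)}{|X|^2}.$$
We claim that $\inf_O\|D_X\|>0$ for some $\kappa$. Otherwise there are $\kappa_j\to0$ and $X_j\in O$ with $\|D_{X_j}\|\le\kappa_j^2$. Then $[X_j,\xi]\to0$, and
$$([A,X_j],X_j)/|X_j|^2\to0\qquad(A\in\mathfrak z_{\mathfrak h}(\xi)).$$
A bounded subsequence would give a point of $O$ commuting with $\xi$. Hence $|X_j|\to\infty$, and a limit point $E$ of $X_j/|X_j|$ is a non-zero nilpotent element commuting with $\xi$. It satisfies $([A,E],E)=0$ for all $A\in\mathfrak z_{\mathfrak h}(\xi)$. But (C2) provides such an $A$ with $[A,E]=2E$. This proves the claim.

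Let $A(X)\in\mathfrak h$ be the unit vector on which $D_X$ is largest. The flow $\dot X=-[A(X),X]$ on $O$ is complete, and $\psi$ decreases along it at a uniform positive rate. As $\log|X|$ is bounded below on $O$, the flow moves every compact set into $V_\xi^-$. Thus $\xi\notin\gamma^*$. ∎

The map $-\theta$ preserves $\mathfrak q_k$, and dual cones are closed. The two lemmas therefore give:

**Theorem 1.4.4.** *We have $\bigcup_{V\in\mathcal V_k}\gamma_V^*=\overline{\mathfrak q_k}$.* ∎

## 2. Boundary values of cohomology classes

We now define the boundary value mapping attached to a cycle and show that the dual cone describes its range exactly.

### 2.1. Tuboids

The map $[g,X]\mapsto g\exp(iX)G_{\mathbb C}^\tau$ is a local diffeomorphism from a $G$-invariant neighbourhood $\mathcal N$ of the zero section of $TY$ into $G_{\mathbb C}/G^\tau_{\mathbb C}$. It makes $\mathcal N$ a complexification of $Y$. If $H=G^\tau$, it is injective near the zero section.

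Let $V$ be a chamber cone and put $\mathbf V=G\times_HV$.

**Definition 2.1.1. (Tuboids)** A *tuboid with profile* $\mathbf V$ is an open set $U\subseteq\mathbf V\cap\mathcal N$ such that every point of $\mathbf V$ has a neighbourhood $W$ with $]0,\varepsilon[\,\cdot W\subseteq U$ for some $\varepsilon>0$. We set
$$\mathbf H^d(V)=\varinjlim_U H^d(U,\mathcal O\otimes\mathcal L),\qquad \mathbf H_k=\bigoplus_{V\in\mathcal V_k}\mathbf H^{d(V)}(V).$$ ∎

Thus elements of $\mathbf H^d(V)$ are represented by $\bar\partial$-closed $\mathcal L$-valued $(0,d)$-forms. The group $G$ permutes the tuboids and acts on these spaces.

### 2.2. The boundary value mapping

Let $n=\dim Y$, and let $\mathcal A$ and $\mathcal B$ be the sheaves of analytic functions and hyperfunctions on $Y$. We recall three facts from [SKK73] and [KS90, §§3.7, 4.2, 11.5].

**(M1)** The specialization $\nu$ of $\mathcal O$ along $Y$ is a conic complex of sheaves on $TY$, and $\mathbf H^d(V)=H^d(\mathbf V,\nu\otimes\mathcal L)$.

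**(M2)** The Fourier–Sato transform $\mathcal S\mapsto\mathcal S^\wedge$ is an equivalence between the bounded derived categories of conic sheaves on $TY$ and on $T^*Y$. We choose its sign so that the stalk at $\xi$ is the compactly supported cohomology of $\mathcal S$ on the half-space $\{\xi\ge0\}$.

**(M3)** The complex $\mathcal C=\nu^\wedge\otimes\mathrm{or}_Y[n]$ is a sheaf, the sheaf of microfunctions. It induces a flabby sheaf on the cosphere bundle. We have $\Gamma(T^*Y,\mathcal C)=\mathcal B(Y)$, and $\iota^!\mathcal C=\mathcal A$ for the zero section $\iota$.

For $u\in\mathcal B(Y)$, let $\mathrm{WF}_A(u)$ be the support of the corresponding section of $\mathcal C$, with the zero section removed. For distributions this is Hörmander's analytic wave front set [B77].

**Lemma 2.2.1.** *Let $\mathcal S$ be a conic sheaf of complex vector spaces on $T^*Y$ whose restriction to the zero section is a local system of finite rank. Then $\mathrm{Ext}^i(\mathcal S,\mathcal C)=0$ for $i>0$.*

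**Proof.** The sheaf $\mathcal S$ is an extension of $\iota_*\iota^{-1}\mathcal S$ by a sheaf extended by zero from $T^*Y\setminus Y$. For the former, the Ext groups are $H^i(Y,(\iota^{-1}\mathcal S)^*\otimes\mathcal A)$. These vanish by Theorem B for real analytic manifolds.

For the latter, the Ext groups can be computed on the cosphere bundle, where $\mathcal C$ is flabby. A flabby sheaf of vector spaces is injective. This follows from Baer's criterion, because every subsheaf of $\mathbb C_U$ has the form $\mathbb C_{U'}$ with $U'\subseteq U$ open. ∎

Extend $\mathcal L$ by zero from $\mathbf V$ to $TY$. Let $\mathcal S_d(V)$ be the cohomology sheaf in degree $-d$ of $\mathcal L^\wedge\otimes\mathrm{or}_Y[n]$. By Poincaré duality its stalk at $[g,\xi]$ is
$$H_c^{n-d}(V\setminus V_\xi^-;\mathcal L\otimes\mathrm{or})=H_d(V,V_\xi^-;\mathcal L).\tag{2.2.1}$$
On the zero section it is the local system with fibre $H_d(V;\mathcal L)$. By (M1)–(M3),
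$$\mathbf H^d(V)=\mathrm{Ext}^d(\mathcal L,\nu)=\mathrm{Ext}^d(\mathcal L^\wedge\otimes\mathrm{or}_Y[n],\mathcal C).$$
Lemma 2.2.1 makes the associated spectral sequence degenerate. We obtain a natural isomorphism
$$\mathbf H^d(V)\simeq\mathrm{Hom}(\mathcal S_d(V),\mathcal C).\tag{2.2.2}$$

The $H$-invariant class $\gamma_V$ defines a $G$-invariant global section of $\mathcal S_{d(V)}(V)$. Its germ at $[g,\xi]$ is the image of $\gamma_V$ in (2.2.1). The support of this section is therefore $G\times_H\gamma_V^*$.

**Definition 2.2.2. (Boundary values)** For $\alpha=(\alpha_V)\in\mathbf H_k$ we set, using (2.2.2),
$$b(\alpha)=\sum_{V\in\mathcal V_k}\alpha_V(\gamma_V)\in\Gamma(T^*Y,\mathcal C)=\mathcal B(Y).$$ ∎

The mapping $b$ is linear and $G$-equivariant.

**Remark 2.2.3.** In classical terms $b$ has the following meaning. Work over a small coordinate patch, and cover the cycle by finitely many open convex cones inside the profile. On their union, $\alpha_V$ is given by a Čech cocycle of holomorphic functions $F_I$, and $\gamma_V$ by a cycle $\sum c_I[I]$ of the nerve. The Fourier–Sato transform replaces each convex cone in the Čech resolution by its dual cone. Up to an overall sign convention, $\alpha_V(\gamma_V)$ is thus $\sum c_I\,b(F_I)$, where $b(F_I)$ is the ordinary boundary value. ∎

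### 2.3. The range of the boundary value mapping

**Proposition 2.3.1.** *The range of $b$ on $\mathbf H_k$ consists of all $u\in\mathcal B(Y)$ with*
$$\mathrm{WF}_A(u)\subseteq\Sigma:=G\times_H\bigcup_{V\in\mathcal V_k}\gamma_V^*.$$

**Proof.** Put $\mathcal S=\bigoplus_V\mathcal S_{d(V)}(V)$. The section $(\gamma_V)_V$ has support $\Sigma$, so it generates a subsheaf isomorphic to $\mathbb C_\Sigma$. By definition, $b$ is the restriction map
$$\mathrm{Hom}(\mathcal S,\mathcal C)\to\mathrm{Hom}(\mathbb C_\Sigma,\mathcal C)=\Gamma_\Sigma(T^*Y,\mathcal C).$$
The quotient $\mathcal S/\mathbb C_\Sigma$ satisfies the hypothesis of Lemma 2.2.1. Hence this map is onto. ∎

Together with Theorem 1.4.4 this yields:

**Theorem 2.3.2.** *For every $k$,*
$$b(\mathbf H_k)=\{u\in\mathcal B(Y):\mathrm{WF}_A(u)\subseteq G\times_H\overline{\mathfrak q_k}\}.$$ ∎

## 3. An application: the realization of the Plancherel decomposition

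It remains to locate the series of $L^2(Y)$ in the cotangent bundle. The difficulty lies in the singular covectors, where the infinitesimal character does not suffice. We first recall the Plancherel theorem. Then we derive conditions on the wave front set from the inducing data, and finally we compare them with Proposition 1.2.1.

### 3.1. The Plancherel theorem

Fix a maximal abelian subspace $\mathfrak a_{\mathfrak q}\subseteq\mathfrak p\cap\mathfrak q$. Each $A\in\mathfrak a_{\mathfrak q}$ defines a parabolic subgroup $P=LN$, where $L=Z_G(A)$ and $\mathfrak n$ is the sum of the positive eigenspaces of $\mathrm{ad}\,A$. Let $\mathfrak a_P^+$ be the set of all $A$ which give $P$, and let $\mathfrak a_P$ be its span. We have the usual decomposition $L=M\times\exp\mathfrak a_P$.

Call $P$ *cuspidal* if $\mathfrak m\cap\mathfrak q$ has a Cartan subspace $\mathfrak t\subseteq\mathfrak k$. Then $\mathfrak c_P=\mathfrak t+\mathfrak a_P$ is a Cartan subspace of $\mathfrak q$ of split dimension $\dim\mathfrak a_P$. Let $\mathcal P$ be a set of representatives for the $N_{H\cap K}(\mathfrak a_{\mathfrak q})$-classes of cuspidal $P$. For $P\in\mathcal P$ put
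$$\mathcal T_P=L^2_{\rm disc}(M/M\cap H)\,\widehat\otimes\,L^2(-\mathfrak a_P^+).$$
Here $M$ acts on the first factor, $\exp A$ acts by multiplication with $\mu\mapsto e^{iB(\mu,A)}$ on the second, and $N$ acts trivially. We realize $\mathrm{Ind}_P^G\mathcal T_P$ in functions on $G$, with $G$ acting by right translation and the inner product given by integration over $K$.

**Theorem 3.1.1.** ([D98], [vdBS05a,b], [OM84]) *There is a unitary $G$-isomorphism*
$$(\mathcal F_P)_P:L^2(Y)\to\bigoplus_{P\in\mathcal P}\mathrm{Ind}_P^G\mathcal T_P,$$
*and the following assertions hold.*

(i) *If $\phi\in C_c^\infty(Y)$ has support disjoint from $\overline{PH}/H$, then $(\mathcal F_P\phi)(\mathbf 1)=0$.*

(ii) *Relative to a $\tau$-stable Cartan subalgebra of $\mathfrak m$ containing $\mathfrak t$, the constituents of $L^2_{\rm disc}(M/M\cap H)$ have infinitesimal characters $\rho_0+i\Lambda$, with $\Lambda\in\mathfrak t$ and $\rho_0$ fixed.* ∎

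Let us explain how this form is read off from the sources. They use one parabolic subgroup in each association class, and integrate over a fundamental domain which may be taken to be a union of chambers. By the Maass–Selberg relations [vdBS05a, §18], the parabolic subgroup can be chosen separately on each chamber. The multiplicity spaces are orthogonal sums over the open double cosets $PwH$, and we have replaced $(P,w)$ by $w^{-1}Pw$.

The Fourier transform is defined by normalized $H$-fixed distribution vectors [vdBS05b, §11]. These arise from the unnormalized vectors $j$ of [CD94] for the opposite parabolic subgroup by a standard intertwining operator. For almost every unitary parameter that operator is a positive multiple of a unitary one, which we absorb into the transform. The components of $\mathcal F_P\phi$ are then scalar multiples of $\pi(\phi)j$, with $j$ attached to $PH$. Since $j$ is the meromorphic continuation of a function vanishing off $PH$, we get (i). Assertion (ii) expresses the reality of the discrete series parameters [OM84]; see also [vdBS05a, §16].

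Write $L^2(Y)_P$ for the summand belonging to $P$, and put
$$L^2(Y)_k=\bigoplus_{\dim\mathfrak a_P=k}L^2(Y)_P.$$
The corresponding components of $f\in L^2(Y)$ are denoted by $f_P$ and $f_k$.

### 3.2. The wave front set of a wave packet

We use the standard rules for $\mathrm{WF}_A$ under non-characteristic restriction and proper direct image ([H90, §8.5], [SKK73]). We also use that the wave front set of a solution of an analytic differential equation lies in the characteristic set [H90, Th. 8.6.1].

**Proposition 3.2.1.** *Let $f\in L^2(Y)_P$ and $[g',\xi]\in\mathrm{WF}_A(f)$. Then there are $g\in\overline{PH}$ and $\sigma\in\mathfrak t+\overline{\mathfrak a_P^+}$ such that $g\xi\in\mathfrak l+\mathfrak n$ and*
$$p\big((g\xi)_{\mathfrak l}\big)=p(\sigma)\qquad\text{for all }\mathfrak l\text{-invariant polynomials }p\text{ on }\mathfrak l.\tag{3.2.1}$$

**Proof.** Let $\ell$ be the left regular representation. For $\phi\in C_c^\infty(Y)$, the vector $\mathcal F_P\phi$ is smooth. By the Sobolev lemma on $K$, the formula $\Phi(\phi)=(\mathcal F_P\phi)(\mathbf 1)$ defines a continuous map $\Phi:C_c^\infty(Y)\to\mathcal T_P$. It is $P$-equivariant up to the usual $\rho$-shift. With $s=\mathcal F_Pf$ we have
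$$\int_Y\phi\,\bar f=\int_K\langle\Phi(\ell(x)\phi),s(x)\rangle\,dx.\tag{3.2.2}$$

The spectral parameter of $\mathcal T_P$ is $\lambda=\Lambda+\mu\in\mathfrak t-\mathfrak a_P^+$. For $t\in\mathfrak c_P$, let $U_t$ be the unitary operator on $\mathcal T_P$ given by multiplication with $e^{iB(\lambda,t)}$. Define distributions on $K\times Y$ by
$$F_t(\psi)=\int_K\langle U_t\Phi(\psi(x,\cdot)),s(x)\rangle\,dx.$$
This family is bounded and continuous in $t$, so it defines a distribution $F$ on $K\times Y\times\mathfrak c_P$. Consider an element of $\mathrm{WF}_A(F)$ with $Y$-component $[g,\xi]$ and with covector $\sigma$ in the variable $t$. It has four properties.

(a) We have $g\in\overline{PH}$, by Theorem 3.1.1(i).

(b) The vector fields on $Y$ generated by $\mathfrak n$ annihilate $F$. The field generated by $X$ has symbol $iB(g\xi,X)$. Hence $g\xi\in\mathfrak n^\perp=\mathfrak l+\mathfrak n$.

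(c) Let $p$ be invariant and homogeneous of degree $m>0$. Let $z\in\mathcal Z(\mathfrak l)$ be its symmetrization and $\chi_z$ the Harish-Chandra image of $z$. By Theorem 3.1.1(ii),
$$\Phi(\ell(z)\phi)=\chi_z(\rho_1+i\lambda)\,\Phi(\phi)$$
with a constant $\rho_1$. Therefore
$$\big({}^t\ell(z)-\chi_z(\rho_1+\partial_t)\big)F=0.$$
The principal symbol of this operator is $i^m\big(p((g\xi)_{\mathfrak l})-p(\sigma)\big)$. This gives (3.2.1).

(d) Multiply $F$ by a cutoff function in a chart of $K\times Y$. The result is tempered, and its Fourier transform is supported where $\sigma\in\mathfrak t-\overline{\mathfrak a_P^+}$. By [H90, Lemma 8.4.17], the same condition holds on $\mathrm{WF}_A(F)$.

Since $\sigma$ is semisimple, (c) shows that $\xi=0$ forces $\sigma=0$. Thus restriction to $t=0$ is non-characteristic, and $\mathrm{WF}_A(F_0)$ is contained in the projection of $\mathrm{WF}_A(F)$.

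By (3.2.2), $\bar f$ is the direct image of $F_0$ under the proper submersion $(x,y)\mapsto x^{-1}y$. So if $[g',\xi]\in\mathrm{WF}_A(\bar f)$, then (a)–(d) hold for some $\sigma$ and some $g\in Kg'$. Finally, $\mathrm{WF}_A(f)=-\mathrm{WF}_A(\bar f)$, and changing the signs of $\xi$ and $\sigma$ completes the proof. ∎

### 3.3. The singular spectrum of the series

**Theorem 3.3.1.** *Let $f\in L^2(Y)_P$, let $k=\dim\mathfrak a_P$, and let $[g',\xi]\in\mathrm{WF}_A(f)$. Then*
$$\xi_h\in H\,\overline{\mathfrak a_P^+}\qquad\text{and}\qquad\xi\in\overline{\mathfrak q_k}.$$

**Proof.** Take $g$ and $\sigma=T+A$ from Proposition 3.2.1, with $T\in\mathfrak t$ and $A\in\overline{\mathfrak a_P^+}$. After multiplying $g$ on the left by an element of $N$, we may assume that $g\xi_s\in\mathfrak l$. By (3.2.1), $g\xi_s=l\sigma$ for some $l$ in the connected complex group with Lie algebra $\mathfrak l_{\mathbb C}$. Since $\mathfrak a_P$ is central in $\mathfrak l$, we get
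$$g\xi_h=A,\qquad g\xi_e=lT.$$

*Step 1: the hyperbolic part.* Let $Q\supseteq P$ be the parabolic subgroup defined by $A$, and let $\mathfrak u$ be the nilradical of its Lie algebra. The Lie algebra of $g^{-1}Qg$ is the sum of the non-negative eigenspaces of $\mathrm{ad}\,\xi_h$. Since $\tau\xi_h=-\xi_h$, it spans $\mathfrak g$ together with $\mathfrak h$. Thus $QgH$ is open.

As $g\in\overline{PH}$, this double coset meets $PH$, and so it equals $QH$. Write $g=uh$ with $u\in Q$ and $h\in H$. Then
$$h\xi_h-A=u^{-1}A-A\in\mathfrak u\cap\mathfrak q.$$
This intersection is zero, because $\tau\mathfrak u\cap\mathfrak u=0$. Hence $h\xi_h=A$, which is the first assertion. As $A\in\mathfrak c_P$, we also obtain $r_-(\xi_h)\le k$.

*Step 2: the elliptic part.* We show that $r_+(\xi_e)\ge k$. Let $\mathfrak g'=\mathfrak z_{\mathfrak g}(\xi_e)$ and let $G'$ be its analytic subgroup. Then $G'$ is Zariski dense in the connected group $G'_{\mathbb C}=Z_{G_{\mathbb C}}(\xi_e)$. Put $H'_{\mathbb C}=H_{\mathbb C}\cap G'_{\mathbb C}$.

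The space $\mathfrak a'=g^{-1}\mathfrak a_P$ is a $k$-dimensional abelian subspace of hyperbolic elements of $\mathfrak g'$. We have to move it into $\mathfrak q$. By (C1) and (C5) there is $h_1\in H_{\mathbb C}$ with $h_1T=\xi_e$. Then $y=h_1l^{-1}g$ lies in $G'_{\mathbb C}$, and
$$y\mathfrak a'=h_1\mathfrak a_P\subseteq\mathfrak q_{\mathbb C}.$$

A generic element of $\mathfrak a'$ defines a parabolic subgroup $R\subseteq G'_{\mathbb C}$. Its Lie algebra is $\mathfrak r=\mathfrak l'+\mathfrak n'$, where $\mathfrak l'$ is the centralizer of $\mathfrak a'$, and both summands are stable under complex conjugation. The algebra $\tau(y\mathfrak r)$ is opposite to $y\mathfrak r$. Hence $H'_{\mathbb C}yR$ is Zariski open and contains some $g_0\in G'$. After multiplying $y$ on the left by an element of $H'_{\mathbb C}$, we may assume that $y\in g_0R$.

Now $y\mathfrak r=g_0\mathfrak r$ and $y\mathfrak n'=g_0\mathfrak n'$ are stable under complex conjugation, and so is $y\mathfrak l'=y\mathfrak r\cap\tau(y\mathfrak r)$. For $X\in\mathfrak a'$ we have $yX-g_0X\in y\mathfrak n'$, and $g_0X$ is real. Therefore
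$$yX-\overline{yX}\in y\mathfrak l'\cap y\mathfrak n'=0.$$
So $y\mathfrak a'$ is a $k$-dimensional abelian subspace of hyperbolic elements of $\mathfrak q$ commuting with $\xi_e$. This proves $r_+(\xi_e)\ge k$.

By (1.2.1), the two steps give $r_-(\xi_s)\le k\le r_+(\xi_s)$. Proposition 1.2.1 now shows that $\xi\in\overline{\mathfrak q_k}$. ∎

### 3.4. The realization theorem

**Theorem 3.4.1. (Realization of the spectrum)** *For every $k$ the following assertions hold.*

(i) *Every function in $L^2(Y)_k$ is the boundary value of a class in $\mathbf H_k$.*

(ii) *Every $f\in L^2(Y)_k$ satisfies $\mathrm{WF}_A(f)\subseteq G\times_H(\overline{\mathfrak q_k}\setminus\{0\})$, and equality holds for some $f$.*

(iii) *If $f\in L^2(Y)$ is written in any way as $\sum_j b(\alpha_j)$ with $\alpha_j\in\mathbf H_j$, then $\mathrm{WF}_A(b(\alpha_k)-f_k)$ contains no regular semisimple covector.*

**Proof.** The inclusion in (ii) is Theorem 3.3.1. By Theorem 2.3.2 it implies (i).

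By Baire's theorem there is an $f\in L^2(Y)$ whose wave front set contains every non-zero covector. The components $f_j$ with $j\ne k$ have no wave front over $\mathfrak q_k$. Hence the closed set $\mathrm{WF}_A(f_k)$ contains $G\times_H\mathfrak q_k$, which completes (ii).

For (iii), put $u_j=b(\alpha_j)-f_j$. Its wave front set lies over $\overline{\mathfrak q_j}$, and $u_k=-\sum_{j\ne k}u_j$. So $\mathrm{WF}_A(u_k)$ lies over $\overline{\mathfrak q_k}\cap\bigcup_{j\neq k}\overline{\mathfrak q_j}$. This set contains no regular semisimple element. ∎

We turn to the finer decomposition. For $P\in\mathcal P$ with $\dim\mathfrak a_P=k$, put
$$\mathfrak q_P=\{\xi\in\mathfrak q_k:\xi_h\in H\mathfrak a_P^+\}.$$
If $\xi\in\mathfrak q_k$ and $\xi_h\in\mathfrak a_P^+$, then the split part of the Cartan subspace of $\xi$ contains $\mathfrak a_P$, hence equals it. So $\mathfrak q_P$ is open. It is non-empty because it contains the regular elements of $\mathfrak t+\mathfrak a_P^+$. Every Cartan subspace is conjugate to a $\theta$-stable one with split part in $\mathfrak a_{\mathfrak q}$, and a generic element of this split part defines a cuspidal parabolic subgroup. Thus the union of the cones $\mathfrak q_P$ is dense in $\mathfrak q$.

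**Theorem 3.4.2. (Separation of the summands)** *The cones $\mathfrak q_P$, $P\in\mathcal P$, are pairwise disjoint. For every $f\in L^2(Y)$, the set $G\times_H\mathfrak q_P$ meets neither $\mathrm{WF}_A(f-f_P)$ nor $\mathrm{WF}_A(f_{P'})$ for any $P'\ne P$.*

**Proof.** Let $\xi\in\mathfrak q_P$. Suppose that $\xi\in\overline{\mathfrak q_{k'}}$ and $\xi_h\in H\overline{\mathfrak a_{P'}^+}$, where $k'=\dim\mathfrak a_{P'}$. By Theorem 3.3.1, all assertions follow once we show that $P'=P$.

The first condition gives $k'=\dim\mathfrak a_P$. Elements of $\mathfrak a_{\mathfrak q}$ which are $H$-conjugate are conjugate under $N_{H\cap K}(\mathfrak a_{\mathfrak q})$. So the second condition says that $\mathfrak a_P^+$ is conjugate under this group to a face of $\overline{\mathfrak a_{P'}^+}$. The dimensions agree, so this face is $\mathfrak a_{P'}^+$, and $P=P'$. ∎

For the non-compactly causal spaces of [GKÓ04], the minimal $P\in\mathcal P$ satisfy $M\subseteq H$. The corresponding spaces $L^2(Y)_P$ are then multiplicity free with full spectrum, and their sum is $L^2(Y)_{\rm mc}$. Theorem 3.4.1 realizes all of them by boundary values, and Theorem 3.4.2 distinguishes them by cones in $T^*Y$. This answers the question of [GKÓ03] in microlocal form.

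**Corollary 3.4.3.** *Every point of $Y$ has a neighbourhood $U$ such that, for each $P\in\mathcal P$, the restrictions of the functions in $L^2(Y)_P$ are dense in $L^2(U)$. In particular this holds for the discrete spectrum whenever it is non-zero.*

**Proof.** As $\mathcal P$ is finite, we may fix $P$. Choose a relatively compact neighbourhood $U$ and a real analytic function $\rho$ near $\overline U$ with $d\rho\in G\times_H\mathfrak q_P$ on $\overline U$. Suppose that $0\ne f\in L^2(U)$, extended by zero, is orthogonal to $L^2(Y)_P$. At a point where $\rho$ is maximal on $\mathrm{supp}\,f$, we have $d\rho\in\mathrm{WF}_A(f)$ by [H90, Th. 8.5.6]. Since $f=f-f_P$, this contradicts Theorem 3.4.2. ∎

### 3.5. Examples and concluding remarks

For $Y=\mathrm{Sl}(2,\mathbb R)/\mathrm{SO}(1,1)$ the chamber cones are the four quadrants cut out by the null lines, and all degrees are zero. The two hyperbolic quadrants carry the continuous spectrum, and the two elliptic ones carry the discrete spectrum.

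Let $Y$ be a real hyperboloid with $a=\dim\mathfrak p\cap\mathfrak q\ge2$ and $a'=\dim\mathfrak k\cap\mathfrak q\ge2$. The chamber cones are $\{B>0\}$ and $\{B<0\}$, and the cycles are spheres. The continuous spectrum is realized in degree $a-1$ and the discrete spectrum in degree $a'-1$.

For $Y=\mathrm{Sl}(3,\mathbb R)/\mathrm{SO}(2,1)$ the most continuous spectrum has multiplicity three, and the Hardy space of [GKÓ04] gives one copy. Here $\mathcal V_2$ consists of three cones whose cycles are circles. Thus all three copies are realized in degree one.

Series with the same number of continuous parameters were grouped together because Proposition 1.2.1 has no analogue for a single class of Cartan subspaces. For $\mathrm{Sp}(2,\mathbb R)/\mathrm{Gl}(2,\mathbb R)$, the space $\mathfrak q$ consists of pairs $(S,S')$ of symmetric $2\times2$ matrices. The nilpotent element $(\mathbf 1,0)$ has semisimple part $0$, which lies in every Cartan subspace. But $SS'$ has real eigenvalues at all nearby points, so $(\mathbf 1,0)$ is not a limit of elements of the class with non-real eigenvalues.

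Finally, every real analytic function belongs to each $b(\mathbf H_k)$. Germs of tubes can therefore determine the Plancherel components only in a microlocal sense, as in Theorem 3.4.1(iii). We leave open whether the classes can be chosen equivariantly on $G$-invariant domains, with a growth condition that characterizes $L^2(Y)_k$ exactly.
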